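\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\F{\mathcal{F}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\UU{\mathfrak{U}}
\def\hxi{{}^*\xi}

\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Infinite sums and products in the rationals]
{Iterated hyper-extensions and the infinite sums and products
problem in the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite coloring of the rational numbers for which no
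infinite set is monochromatic together with its pairwise sums and
pairwise products. This settles a problem left open by Hindman, Ivan
and Leader. The proof uses Di Nasso's iterated hyper-extensions, and
it works in every countable field of characteristic zero. We also show
that no non-principal ultrafilter on the real or complex numbers is
idempotent for both addition and multiplication.
\end{abstract}

\maketitle

\section*{Introduction}

By Hindman's Theorem \cite{h74}, every finite coloring of $\N$ admits
an infinite set whose finite sums are monochromatic, and hence also
one whose finite products are monochromatic. Hindman showed that one
set cannot always do both, even if only its elements and their
pairwise sums and products are considered \cite{h80,h84}. There are
reasons to expect more in a field. Every measurable finite coloring of
$(0,1)$ admits an infinite set with all finite sums and products in
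one color \cite{bhl}. For arbitrary finite colorings of $\Q$, Alweiss
\cite{al} found arbitrarily large finite sets with this property,
extending a theorem of Bowen and Sabok \cite{bs}.

Whether an infinite such set can always be found in $\Q$ was left open
by Hindman, Ivan and Leader \cite{hil}. Their theorem, the strongest
earlier result that we know of, gives a finite coloring of $\Q$ for
which no infinite set \emph{whose denominators involve only finitely
many primes} has all its finite sums and products monochromatic.
We remove the restriction on the denominators, we use sums and products
of only two terms, and we allow much larger fields.

\medskip
\noindent
\textbf{Theorem.}
\emph{Let $K$ be $\Q$, or any other countable field of characteristic
zero. There is a finite coloring of $K$ such that for no infinite
$X\subseteq K$ is the set
$$X\ \cup\ \{x+y\mid x,y\in X,\ x\ne y\}\ \cup\
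\{xy\mid x,y\in X,\ x\ne y\}$$
monochromatic.}

\medskip
Our starting point is the idea of Di Nasso \cite{dn} of representing
an ultrafilter $\U$ by a nonstandard point $\xi$, and $\U\oplus\U$ by
the point $\xi+\hxi$ of a second hyper-extension. Idempotency of $\U$
and of its multiples then becomes a matter of ordinary arithmetic.
In these terms, we need a coloring that never gives the same color to
$\xi$, $\xi+\hxi$ and $\xi\cdot\hxi$. We show that a single finite
coloring can force all the multiples $q\xi$, $q\in K$, to share
certain properties of additive idempotents. This gives enough
information to compute the color of $\xi\cdot\hxi$.

For uncountable fields we obtain two partial results. One of them is
that no non-principal ultrafilter on $\C$ is idempotent for both
operations. The coloring problem for $\R$ itself is not settled here,
and it is discussed with other questions in the last section.

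\smallskip
The prerequisites are ultrafilters, the transfer principle and
standard parts; see \cite{hs} and \cite{go}. What we need about
iterated hyper-extensions is recalled in Section \ref{sec-iterated}.

\bigskip
\section{Strings of digits}\label{sec-strings}

This section uses no nonstandard analysis. We expand the elements of a
countable field into finite strings, in such a way that adding a small
element amounts to concatenation.

\smallskip
We write $\T=\R/\Z$, and $\|t\|$ for the distance from $t\in\T$ to
$0$. The \emph{quarters} of $\T$ are the four arcs $[j/4,(j+1)/4)$.
For a subset $X$ of a field, put
$$\mathrm{SP}(X)\ =\ X\cup\{x+y,\ xy\mid x,y\in X,\ x\ne y\}.$$
Every countable field of characteristic zero embeds in $\C$. So, until
the end of Section \ref{sec-main}, $K$ is a fixed countable subfield of
$\C$ with the induced topology, and $K^\times=K\setminus\{0\}$.

Since $K$ is countable, we can choose a real number $b\in(3,4)$ such
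that $b^m\ne|q|$ for all $q\in K$ and all integers $m\ne0$. Define a
continuous homomorphism $\chi:\C^\times\to\T$ by
$$\chi(z)\ =\ \log_b|z|\pmod 1.$$
By the choice of $b$, and because $1/2<\log_b2<2/3$, we have
\begin{equation}\label{eq-chi}
\chi(q)=0\Leftrightarrow|q|=1\quad(q\in K^\times),
\qquad\text{and}\qquad\|\chi(2)\|>1/3.
\end{equation}

The model for our strings is the greedy Egyptian fraction expansion
of a rational number in $(0,1)$. For example, $2/3$ has the expansion
$\langle 1/2,1/6\rangle$. For every small enough rational $y>0$, the
expansion of $2/3+y$ consists of $1/2$ and $1/6$ followed by the
expansion of $y$. The next lemma produces such expansions in $K$. It
is in the spirit of Zelenyuk's local isomorphisms between countable
topological groups (see \cite{ze}), with additional control on the
size of the digits.

\medskip
\begin{lemma}\label{lem-strings}
One can assign to every $z\in K^\times$ a nonempty finite string
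$\sigma(z)=\langle d_1,\ldots,d_k\rangle$ of elements of $K^\times$ so
that, writing $\first(z)=d_1$ and $\last(z)=d_k$, the following hold:
\begin{enumerate}
\item
$|\first(z)-z|\le|z|^2$.
\item
$|\last(z)|\le2|z|$.
\item
For every $x\in K^\times$ there is $\delta(x)>0$ such that for all
$y\in K^\times$ with $|y|<\delta(x)$ one has $x+y\ne0$ and
$\sigma(x+y)=\sigma(x)^\frown\sigma(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a locally constant function
$h:K^\times\to K^\times$ such that $T(z)=z-h(z)$ satisfies
\begin{equation}\label{eq-T}
|T(z)|\ \le\ \min\{|z|/2,\ |z|^2\},
\end{equation}
and such that every $z\in K^\times$ is sent to $0$ by some iterate
of $T$.

Enumerate $K^\times=\{u_1,u_2,\ldots\}$. At the start of step $n$, the
function $h$ is defined on a set $W_n$ that is clopen in $K$ and
bounded away from $0$. On this set it is locally constant and
satisfies \eqref{eq-T}. We begin with $W_1=\emptyset$.

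Starting from $u_n$, apply $T$ as long as the current point is in
$W_n$. By \eqref{eq-T}, after finitely many applications (possibly
none) we reach a point $v\in K\setminus W_n$. If $v=0$, put
$W_{n+1}=W_n$. Otherwise, consider a disc
$$D\ =\ \{z\in K\mid|z-v|<\rho\}.$$
Take $\rho>0$ so small that $D\cap W_n=\emptyset$ and
$|z-v|\le\min\{|z|/2,|z|^2\}$ on $D$. In particular, $D$ is bounded
away from $0$. Take $\rho$ also outside the countable set
$\{|z-v|\mid z\in K\}$, so that $D$ is clopen in $K$. Define $h=v$ on
$D$ and put $W_{n+1}=W_n\cup D$; then $T(v)=0$. In both cases
$u_n\in W_{n+1}$, and the orbit of $u_n$ reaches $0$. Later steps do
not change the values already assigned, so this defines $h$.

Given $z\in K^\times$, let $k$ be the number of steps after which
$T^kz=0$, and put
$$\sigma(z)\ =\ \langle h(z),h(Tz),\ldots,h(T^{k-1}z)\rangle.$$
Properties (1) and (2) follow from \eqref{eq-T}. For (3), let
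$\sigma(x)$ have length $k$. Choose $\delta(x)$ so that
$T^ix+y\ne0$ and $h(T^ix+y)=h(T^ix)$ whenever $0\le i<k$, $y\in K$ and
$|y|<\delta(x)$. By induction, $T^i(x+y)=T^ix+y$ for all $i\le k$.
Thus the first $k$ digits of $x+y$ are those of $x$, and the remaining
ones are those of $T^k(x+y)=y$.
\end{proof}

\medskip
We now count adjacent pairs of digits of a special kind. Modular
counts of this sort, applied to gaps in the digit expansions of
integers, were used in \cite{dhll} to separate Milliken--Taylor
systems.

\medskip
\begin{definition}
For $z\in K^\times$ with $\sigma(z)=\langle d_1,\ldots,d_k\rangle$, let
$$N(z)\ =\ \tfrac13\cdot\#\big\{\,1\le i<k\ \big|\
\|\chi(d_{i+1})\|<|d_i|\,\big\}\pmod 1.$$
\end{definition}

\medskip
So $N$ takes its values in the subgroup $\{0,1/3,2/3\}$ of $\T$.
Concatenating two strings creates exactly one new adjacent pair.
Therefore, for $x,y\in K^\times$ with $|y|<\delta(x)$,
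\begin{equation}\label{eq-N}
N(x+y)\ =\ N(x)+N(y)+
\begin{cases}
1/3 & \text{if }\|\chi(\first(y))\|<|\last(x)|,\\
0 & \text{otherwise.}
\end{cases}
\end{equation}

\bigskip
\section{Iterated hyper-extensions}\label{sec-iterated}

The material of this section comes from \cite[\S\S2--3]{dn}, where it
is developed for the natural numbers. We use a star map that sends its
universe into itself. It can then be applied twice, and the composition
$**$ also satisfies transfer. Complex numbers and points of $\T$ are
treated as individuals, so they are fixed by the star map.

Let $E\subseteq\C$. Then $E\subseteq{}^*E\subseteq{}^{**}E$. For
$A\subseteq E$, transfer of $A={}^*A\cap E$ gives
${}^*A={}^{**}A\cap{}^*E$. Similarly, ${}^{**}f$ extends ${}^*f$ for
every function $f$ from $E$ to $\C$ or $\T$, so we omit the stars on
functions. A point $\nu\in{}^{**}E$ \emph{generates} the ultrafilter
$$\UU_\nu\ =\ \{A\subseteq E\mid\nu\in{}^{**}A\}.$$
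Given a finite coloring of $E$, the \emph{color of $\nu$} is the color
class that belongs to $\UU_\nu$. For $\xi\in{}^*E$ we have
$\xi\in{}^*A\Leftrightarrow\hxi\in{}^{**}A$, and hence
$\UU_\xi=\UU_{\hxi}$.

We write $\nu\approx\nu'$ when the distance between $\nu$ and $\nu'$
is smaller than every positive standard real. For $f:E\to\T$, the
standard part $\st f(\nu)$ is the limit of $f$ along $\UU_\nu$. In
particular,
\begin{equation}\label{eq-levels}
f(\xi)\ \approx\ f(\hxi)\qquad\text{for all }\xi\in{}^*E,
\end{equation}
with equality if $f$ has finite range. For the same reason,
$\xi\approx\hxi$ whenever $|\xi|$ is finite.

The next fact lets us check a property of the pair $(\xi,\hxi)$ by
checking it for pairs $(x,\xi)$ with $x$ standard.

\medskip
\begin{proposition}\label{prop-levels}
Let $P\subseteq E\times E$ and $\xi\in{}^*E$. Then
$$(\xi,\hxi)\in{}^{**}P\ \Longleftrightarrow\
\{x\in E\mid(x,\xi)\in{}^*P\}\in\UU_\xi.$$
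\end{proposition}

\begin{proof}
By transfer, the hyper-extension of $\{x\in E\mid(x,\xi)\in{}^*P\}$ is
$\{\eta\in{}^*E\mid(\eta,\hxi)\in{}^{**}P\}$.
\end{proof}

\medskip
\begin{corollary}\label{cor-reduction}
Let $X\subseteq K$ be infinite, with
$\mathrm{SP}(X)\subseteq C\subseteq K$. Then for every
$\xi\in{}^*X\setminus X$, the points $\xi$, $\xi+\hxi$ and
$\xi\cdot\hxi$ all belong to ${}^{**}C$.
\end{corollary}

\begin{proof}
Clearly $\xi\in{}^*C$. For every $x\in X$ we have $x\ne\xi$, so
$x+\xi$ and $x\xi$ belong to ${}^*C$ by transfer. Since $X\in\UU_\xi$,
Proposition \ref{prop-levels} applies.
\end{proof}

\medskip
For ultrafilters on a field, $A\in\U\oplus\V$ means that
$\{x\mid\{y\mid x+y\in A\}\in\V\}\in\U$, and $\U\odot\V$ is defined in
the same way with $xy$ in place of $x+y$. By Proposition
\ref{prop-levels}, if $\xi$ generates $\U$, then $\xi+\hxi$ generates
$\U\oplus\U$ and $\xi\cdot\hxi$ generates $\U\odot\U$.

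\bigskip
\section{A finite substitute for idempotency}\label{sec-substitute}

Suppose that $\UU_\xi$ is additively idempotent, and let $f$ be an
additive homomorphism into $\T$. Then
$$f(\xi)\ \approx\ f(\xi+\hxi)\ \approx\ 2f(\xi),$$
and so $f(\xi)\approx0$. Here we used that $\xi$ and $\xi+\hxi$ have
the same color in \emph{every} finite coloring. The following lemma
draws the same conclusion from one coloring, for countably many
functions at once. The functions need not be homomorphisms, and this
will be essential.

\medskip
\begin{definition}
A family $\F$ of functions $E\to\T$ \emph{has halves} if for every
$f\in\F$ there is $g\in\F$ with $2g=f$.
\end{definition}

\medskip
\begin{lemma}\label{lem-forcing}
Let $\F$ be a nonempty countable family of functions $E\to\T$ that has
halves. There is a coloring of $E$ with at most $49$ colors that has
the following property. If $\xi,\eta\in{}^{**}E$ have the same color and
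$$f(\eta)\approx2f(\xi)\quad\text{for all }f\in\F,$$
then $f(\xi)\approx0$ for all $f\in\F$.
\end{lemma}

\begin{proof}
List $\F=\{f_1,f_2,\ldots\}$, with repetitions allowed. Choose
$f_{n,k}\in\F$, for $n\ge1$ and $k\ge0$, so that $f_{n,0}=f_n$ and
$2f_{n,k+1}=f_{n,k}$. For $z\in E$ put
$$r(z)=\max_{n\ge1}\,8^{-n}\|f_n(z)\|,\qquad
R(z)=\max_{n\ge1,\,k\ge0}\,2^{-k}8^{-n}\|f_{n,k}(z)\|.$$
Then $r(z)\le R(z)\le1/16$. The points with $r(z)=0$ form one color
class. Every other point $z$ is colored by the following data, for
which there are at most $6\cdot2\cdot4=48$ possibilities:
\begin{itemize}
\item[(a)]
the residue of $\lfloor4\log_2R(z)\rfloor$ modulo $6$;
\item[(b)]
whether or not $r(z)>2^{-1/4}R(z)$;
\item[(c)]
the quarter of $\T$ that contains $f_n(z)$, where $n\ge1$ is determined
by $8^{-n-1}<r(z)\le8^{-n}$.
\end{itemize}

Let $\xi,\eta$ be as in the statement. Put $a_{n,k}=\st f_{n,k}(\xi)$,
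so that $\st f_{n,k}(\eta)=2a_{n,k}$ and $2a_{n,k+1}=a_{n,k}$. Let
$s,S,s',S'$ be the standard parts of $r(\xi),R(\xi),r(\eta),R(\eta)$,
respectively. The functions $r$ and $R$ are uniform limits of maxima
over finitely many indices. Hence
\begin{align*}
s&=\max_n8^{-n}\|a_{n,0}\|, &
S&=\max_{n,k}2^{-k}8^{-n}\|a_{n,k}\|,\\
s'&=\max_n8^{-n}\|2a_{n,0}\|, &
S'&=\max_{n,k}2^{-k}8^{-n}\|2a_{n,k}\|.
\end{align*}
Separating the terms with $k=0$ from those with $k\ge1$, we get
\begin{equation}\label{eq-S}
S'\ =\ \max\{s',\,S/2\}.
\end{equation}

We must prove that $s=0$, so assume that $s>0$. Since
$s'\le2s\le2S$, equation \eqref{eq-S} gives $0<S/2\le S'\le2S$. The
integers $\lfloor4\log_2R(\xi)\rfloor$ and
$\lfloor4\log_2R(\eta)\rfloor$ therefore differ by at most $5$. By (a)
they are equal, and so
$$2^{-1/4}S\ \le\ S'\ \le\ 2^{1/4}S.$$
In particular $S'>S/2$, and \eqref{eq-S} yields $S'=s'$. Thus $\eta$
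satisfies the inequality in (b). Then so does $\xi$, which gives
$2^{-1/4}S\le s\le S$. Combining these estimates,
\begin{equation}\label{eq-s}
2^{-1/4}s\ \le\ s'\ \le\ 2^{1/2}s.
\end{equation}

Choose $n$ with $s=8^{-n}\|a_{n,0}\|$, and write $a=a_{n,0}$. If
$\|a\|\le1/4$, then $\|2a\|=2\|a\|$ and $s'\ge2s$, contrary to
\eqref{eq-s}. So $1/4<\|a\|\le1/2$. Together with \eqref{eq-s}, this
places both $s$ and $s'$ in the open interval $(8^{-n-1},8^{-n})$.
Consequently (c) uses this same index $n$ for $\xi$ and for $\eta$, and
$f_n(\xi)$ and $f_n(\eta)$ lie in the same quarter. But then
$\|a\|=\|2a-a\|\le1/4$, a contradiction.
\end{proof}

\bigskip
\section{Sums and products in countable fields}\label{sec-main}

We can now define the coloring. As an abstract group, $\T$ is the
direct sum of $\Q/\Z$ and a $\Q$-vector space of dimension
$\mathfrak{c}$. So we can fix an \emph{injective} homomorphism
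$$\psi:(\C,+)\longrightarrow\T.$$
For $q\in K^\times$, let $e(q)=1/3$ if $|q|=1$, and $e(q)=0$ otherwise.
Define $M_q:K^\times\to\T$ by
$$M_q(z)\ =\ N(qz)+e(q).$$
Consider three countable families of functions $K^\times\to\T$:
\begin{align*}
\F_1&=\{z\mapsto q\log_b|z|\ (\mathrm{mod}\ 1)\mid q\in\Q\},\\
\F_2&=\{z\mapsto\psi(qz)\mid q\in K\},\\
\F_3&=\{M_q,\,-M_q\mid q\in K^\times\}.
\end{align*}
All of them have halves. For the first two, replace $q$ by $q/2$.
For the third, note that $3f=0$, and hence $f=2(-f)$, for all
$f\in\F_3$.

\medskip
\begin{definition}\label{def-coloring}
The color of $z\in K^\times$ consists of the following data:
\begin{itemize}
\item[(C1)]
its colors in the three colorings given by Lemma \ref{lem-forcing} for
$\F_1$, $\F_2$ and $\F_3$;
\item[(C2)]
the quarter of $\T$ that contains $\chi(z)$;
\item[(C3)]
whether or not $z$ belongs to
$A=\{w\in K^\times\mid\|\chi(w)\|<\|\psi(w)\|\}$;
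\item[(C4)]
the value $N(z)$.
\end{itemize}
The point $0$ receives a color of its own.
\end{definition}

\medskip
There are at most $49^3\cdot24+1$ colors, whatever $K$ is. Item (C3) is
modeled on the comparison between the two ends of a binary expansion in
the colorings of $\N$ in \cite{h84,hil}. Here $\chi$ plays the role of
the leading digits, and $\psi$ that of the trailing ones. A reduction
to very large or very small elements, as in Step 2 below, also appears
in \cite{hil}.

\medskip
\begin{theorem}\label{th-nonstandard}
For no $\xi\in{}^*K\setminus K$ do the points $\xi$, $\xi+\hxi$ and
$\xi\cdot\hxi$ all have the same color in the coloring of Definition
\ref{def-coloring}.
\end{theorem}

\begin{proof}
Put $\alpha=\xi+\hxi$ and $\mu=\xi\cdot\hxi$, and suppose that
$\xi,\alpha,\mu$ have the same color. Since $\xi\ne0$, all three are
nonzero.

\smallskip
\emph{Step 1: $\chi(\xi)\approx0$.}
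Every $f\in\F_1$ is a homomorphism on $K^\times$. By
\eqref{eq-levels},
$$f(\mu)\ =\ f(\xi)+f(\hxi)\ \approx\ 2f(\xi).$$
Lemma \ref{lem-forcing} gives $f(\xi)\approx0$ for all $f\in\F_1$, and
in particular for $f=\chi$.

\smallskip
\emph{Step 2: $|\xi|$ is infinite or infinitesimal.}
Otherwise $\xi\approx\hxi\approx c$ for some $c\in\C^\times$, and
$\alpha\approx2c$. By continuity,
$\chi(\alpha)\approx\chi(2)+\chi(\xi)$. Since $\|\chi(2)\|>1/3$, item
(C2) distinguishes $\alpha$ from $\xi$, a contradiction.

\smallskip
\emph{Step 3: $|\xi|$ is not infinite.}
Every $f\in\F_2$ is additive, so $f(\alpha)\approx2f(\xi)$. By Lemma
\ref{lem-forcing},
$$\psi(q\xi)\approx0\quad\text{for all }q\in K.$$
Assume that $|\xi|$ is infinite, and let $x\in K$ with $|x|>1$. Since
$(x+\xi)/\xi\approx1$, we have
$$\chi(x+\xi)\approx\chi(\xi)\approx0,\qquad
\psi(x+\xi)\approx\psi(x)\ne0.$$
Hence $x+\xi\in{}^*A$. On the other hand, by \eqref{eq-chi},
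$$\chi(x\xi)\approx\chi(x)\ne0,\qquad\psi(x\xi)\approx0,$$
and hence $x\xi\notin{}^*A$. The set $\{x\in K\mid|x|>1\}$ belongs to
$\UU_\xi$. By Proposition \ref{prop-levels}, $\alpha\in{}^{**}A$ and
$\mu\notin{}^{**}A$. So (C3) distinguishes $\alpha$ from $\mu$, a
contradiction.

\smallskip
\emph{Step 4: $|\xi|$ is not infinitesimal.}
Assume that it is. We claim that
\begin{equation}\label{eq-double}
N(q\alpha)\ =\ 2N(q\xi)+e(q)\quad\text{for all }q\in K^\times.
\end{equation}

Fix $q$. For every $x\in K^\times$ we have $0<|q\xi|<\delta(qx)$. By
transfer of \eqref{eq-N}, the difference
$N(qx+q\xi)-N(qx)-N(q\xi)$ is $1/3$ if
\begin{equation}\label{eq-test}
\|\chi(\first(q\xi))\|\ <\ |\last(qx)|,
\end{equation}
and is $0$ otherwise. By Lemma \ref{lem-strings}(1) we have
$\first(q\xi)/(q\xi)\approx1$, so Step 1 gives
$$\chi(\first(q\xi))\ \approx\ \chi(q\xi)\ \approx\ \chi(q).$$
There are two cases.
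\begin{itemize}
\item
If $|q|=1$, the left side of \eqref{eq-test} is infinitesimal and the
right side is a positive standard real. So \eqref{eq-test} holds for
all $x\in K^\times$.
\item
If $|q|\ne1$, then $\|\chi(q)\|>0$. By Lemma \ref{lem-strings}(2),
\eqref{eq-test} fails whenever $0<2|qx|<\|\chi(q)\|$. These $x$ form a
set in $\UU_\xi$, because $\xi$ is a nonzero infinitesimal.
\end{itemize}
In both cases, the equality $N(qx+q\xi)=N(qx)+N(q\xi)+e(q)$ holds for
all $x$ in a set of $\UU_\xi$. Proposition \ref{prop-levels} turns it
into
$$N(q\alpha)\ =\ N(q\xi)+N(q\,\hxi)+e(q).$$
Since $N$ has finite range, $N(q\,\hxi)=N(q\xi)$, and
\eqref{eq-double} follows.

Adding $e(q)$ to both sides of \eqref{eq-double}, we obtain
$M_q(\alpha)=2M_q(\xi)$. Thus $f(\alpha)=2f(\xi)$ for all $f\in\F_3$.
By Lemma \ref{lem-forcing}, and because $M_q$ has finite range,
$M_q(\xi)=0$. That is,
$$N(q\xi)\ =\ -e(q)\quad\text{for all }q\in K^\times.$$
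Taking $q=1$ gives $N(\xi)=-1/3$. Taking $q=x$ with $0<|x|<1$ gives
$N(x\xi)=0$. These $x$ form a set in $\UU_\xi$, so $N(\mu)=0$ by
Proposition \ref{prop-levels}. Hence (C4) distinguishes $\xi$ from
$\mu$, a contradiction.

\smallskip
Steps 2, 3 and 4 are incompatible, and the proof is complete.
\end{proof}

\medskip
The theorem of the Introduction follows at once.

\medskip
\begin{theorem}\label{th-main}
Every countable field $K$ of characteristic zero has a coloring with at
most $49^3\cdot24+1$ colors such that $\mathrm{SP}(X)$ is not
monochromatic for any infinite $X\subseteq K$.
\end{theorem}

\begin{proof}
Use the coloring of Definition \ref{def-coloring}. If $X$ is infinite,
there is a point $\xi\in{}^*X\setminus X$, and $\xi\notin K$ because
${}^*X\cap K=X$. If $\mathrm{SP}(X)$ were monochromatic, Corollary
\ref{cor-reduction} would contradict Theorem \ref{th-nonstandard}.
\end{proof}

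\medskip
\begin{corollary}
There is a finite coloring of $\Q$ such that for no sequence
$\langle x_n\mid n\in\N\rangle$ of nonzero rationals is the set
$$\Big\{\sum_{n\in I}x_n,\ \prod_{n\in I}x_n\ \Big|\
I\subset\N\ \text{finite and nonempty}\Big\}$$
monochromatic.
\end{corollary}

\begin{proof}
Use the same coloring. If the terms are distinct, apply Theorem
\ref{th-main}. If a value $x$ is repeated, the set contains $x$ and
$2x$, and these are distinguished by (C2).
\end{proof}

\bigskip
\section{Uncountable fields and simultaneous idempotents}
\label{sec-uncountable}

The number of colors in Theorem \ref{th-main} does not depend on the
field. This allows us to combine the colorings of many countable
subfields of a larger field, such as $\R$.

\medskip
\begin{theorem}\label{th-trdeg}
Every field $F$ of characteristic zero has a finite coloring with the
following property. If $X\subseteq F$ is infinite and $\mathrm{SP}(X)$
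is monochromatic, then $\Q(X)$ has infinite transcendence degree
over $\Q$.
\end{theorem}

\begin{proof}
Fix a transcendence basis $B$ of $F$ over $\Q$. For finite
$S\subseteq B$, let $K_S$ be the countable field of all elements of $F$
that are algebraic over $\Q(S)$. Take colorings $c_S$ of the fields
$K_S$ as in Theorem \ref{th-main}, all with the same finite set of
colors. Since $K_S\cap K_{S'}=K_{S\cap S'}$, for each $z\in F$ there is
a least finite set $S=\supp(z)$ with $z\in K_S$. Give $z$ the color
$c_{\supp(z)}(z)$.

Suppose that $X$ is infinite, that $\mathrm{SP}(X)$ is monochromatic,
and that $\Q(X)$ has finite transcendence degree. Then $\Q(X)$ is
contained in one of the fields $K_S$, so its elements have only
finitely many supports. By the pigeonhole principle and Ramsey's
Theorem, there are an infinite $Y\subseteq X\setminus\{0\}$ and sets
$S,S',S''$ such that
$$\supp(x)=S,\qquad\supp(x+y)=S',\qquad\supp(xy)=S''$$
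for all distinct $x,y\in Y$. Clearly $S',S''\subseteq S$. For distinct
$x,y,z\in Y$ we have
$$2x=(x+y)+(x+z)-(y+z)\in K_{S'},\qquad
x^2=\frac{(xy)(xz)}{yz}\in K_{S''}.$$
Hence $x\in K_{S'}\cap K_{S''}$, and so $S=S'=S''$. Therefore
$\mathrm{SP}(Y)$ is monochromatic for $c_S$, a contradiction.
\end{proof}

\medskip
By the Galvin--Glazer argument (see \cite[Chapter 5]{hs}), a
non-principal ultrafilter on $\R$ that is idempotent for both
operations would yield an infinite set with monochromatic finite sums
and products in every finite coloring. There is no such ultrafilter.

\medskip
\begin{theorem}\label{th-idempotent}
No non-principal ultrafilter $\U$ on $\C$ satisfies
$$\U\oplus\U\ =\ \U\ =\ \U\odot\U.$$
\end{theorem}

\begin{proof}
Suppose that $\U$ is such an ultrafilter. Take the star map to be
$(2^{\mathfrak{c}})^+$-enlarging, as the framework of \cite[\S2]{dn}
permits. Then $\U=\UU_\xi$ for some $\xi\in{}^*\C\setminus\C$, and
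$\xi+\hxi$ and $\xi\cdot\hxi$ also generate $\U$. As observed at the
start of Section \ref{sec-substitute}, it follows that
$\psi(q\xi)\approx0$ for all $q\in\C$.

Let $\kappa$ be the least cardinality of a member of $\U$, and let
$F\in\U$ be a subfield of cardinality $\kappa$. By Theorem
\ref{th-nonstandard}, $\kappa$ is uncountable. Enumerate $F$ in order
type $\kappa$, and for $\beta<\kappa$ let $F_\beta$ be the subfield
generated by the elements of index less than $\beta$. Then
$|F_\beta|<\kappa$, so $\xi\notin{}^*(F_\beta)$.

For each $\beta$, fix an ordered basis of the $F_\beta$-vector space
$F_{\beta+1}/F_\beta$. Every $z\in F\setminus F_0$ lies in
$F_{\beta+1}\setminus F_\beta$ for exactly one $\beta$. Let
$\lambda(z)\in F_\beta^\times$ be the first nonzero coordinate of the
class $z+F_\beta$. If $x\in F_\gamma^\times$ and
$y\in F\setminus F_\gamma$, then $y$, $x+y$ and $xy$ have the same
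index $\beta\ge\gamma$, and we have $\lambda(x+y)=\lambda(y)$ and
$\lambda(xy)=x\lambda(y)$. By transfer,
$$\lambda(x+\xi)=\lambda(\xi)\quad\text{and}\quad
\lambda(x\xi)=x\lambda(\xi)\qquad\text{for all }x\in F^\times.$$

As abstract groups, $\C^\times\cong\T\times\R\cong\T$. Fix an
isomorphism $\theta:\C^\times\to\T$, let $t=\st\theta(\lambda(\xi))$,
and put
$$H\ =\ \{z\in F\setminus F_0\mid
\|\theta(\lambda(z))-t\|<\|\psi(z)\|\}.$$
Let $x\in F\setminus\{0,1\}$. At $z=x+\xi$, the left side of the
defining inequality is infinitesimal, and the right side has standard
part $\|\psi(x)\|>0$. At $z=x\xi$, the left side has standard part
$\|\theta(x)\|>0$, and the right side is infinitesimal. Thus
$x+\xi\in{}^*H$ and $x\xi\notin{}^*H$. Since $F\setminus\{0,1\}\in\U$,
Proposition \ref{prop-levels} gives $H\in\U\oplus\U$ and
$H\notin\U\odot\U$, a contradiction.
\end{proof}

\bigskip
\section{Final remarks}

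Products cannot be replaced by quotients in Theorem \ref{th-main}.
By \cite[Remark 1.8]{quot}, every finite coloring of $\N$ admits an
infinite sequence for which all the numbers $x_i$, $x_i+x_j$ and
$x_j/x_i$, with $i<j$, have the same color. For that pattern our proof
stops at Step 1, because $\chi(\hxi/\xi)\approx0$ whatever the value
of $\chi(\xi)$.

Three questions remain. First, does Theorem \ref{th-main} hold for
$\R$? By \cite{bhl}, a suitable coloring cannot be measurable, and by
Theorem \ref{th-trdeg}, only sets of infinite transcendence degree
remain to be excluded. Our argument does not reach them, since both
Lemma \ref{lem-strings} and Lemma \ref{lem-forcing} depend on
countability. Second, can the elements of $X$ be omitted from
$\mathrm{SP}(X)$ when $K=\Q$? We used the color of $\xi$ itself in each
application of Lemma \ref{lem-forcing}. Patterns of this kind are
discussed in \cite{kmrr} and, over $\N$, in \cite{wit}. Third, what
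happens in the algebraic closure of a finite field, where no
non-trivial absolute value is available?

\bigskip
\end{document}
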